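# Universality in total variation for polynomials in independent Wigner matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p$ be a self-adjoint polynomial in independent Wigner matrices with smooth entry densities, and let $E$ be any energy at which $p-E$ is irreducible. We show that the joint law of all eigenvalues in a fixed interval around $E$ agrees, up to $o(1)$ in total variation, with the law for Gaussian entries reweighted by an explicit function of finitely many traces. On every shrinking interval the weight disappears. Only two moments are matched, and $E$ may be an edge. For a class of polynomials containing the anticommutator, the comparison holds for the entire spectrum. The main step is to exhibit a hidden additive GOE or GUE component.

## 1. Introduction and formulation of the main results

Anderson's local law for the anticommutator [1] opened the problem of carrying universality from Wigner matrices to polynomials in them. Erdős, Krüger and Nemish [9] proved local laws for general polynomials under stability hypotheses, and the edges of quadratic polynomials were treated in [12]. Figalli and Guionnet [11] obtained local universality for nearly linear polynomials in Gaussian matrices. The closest earlier result is that of Guionnet, Huang and Wang [13]: for a noncomposite polynomial, at all but finitely many bulk energies, the eigenvalues within distance $O(1/N)$ converge to the sine process.

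Assuming smooth entry densities, we prove a much stronger form of universality. It covers order $N$ eigenvalues at once and arbitrary measurable statistics of them, and it is not confined to the bulk.

### 1.1. Setup

*1.1.1. Coordinates.* Fix $\beta\in\{1,2\}$. Let $\mathcal H$ be the space of real symmetric ($\beta=1$) or complex hermitian ($\beta=2$) matrices of size $N$, with $\langle A,B\rangle=\frac{\beta N}{2}\operatorname{Tr}AB$. An orthonormal basis $\{B_a\}$ consists of the matrices $\sqrt{2/(\beta N)}\,e_{ii}$, $(e_{il}+e_{li})/\sqrt{\beta N}$ and, if $\beta=2$, $\mathrm i(e_{il}-e_{li})/\sqrt{2N}$, where $i<l$. The standard Gaussian vector of $\mathcal H$ is the GOE or GUE.

*1.1.2. Random matrices.* A *Wigner matrix* is $\sum_a\xi_aB_a$, where the $\xi_a$ are independent, real and centered, and each moment is bounded uniformly in $N$. The off-diagonal coordinates have a common law with variance $1$ and fourth cumulant $\kappa$. The diagonal ones have a common law with variance $\sigma^2$.

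The matrix is *smooth* if these two laws do not depend on $N$ and each has a $C^\infty$ density $\rho$ with $\int|\rho^{(k)}/\rho|^m\rho<\infty$ for all $k,m$. This includes densities $e^{-V}$ with polynomially bounded derivatives of $V$, and convolutions with an arbitrarily narrow Gaussian. A *Wigner tuple* $X=(X_r)$ consists of independent Wigner matrices, with parameters $(\sigma_r,\kappa_r)$. We write $G$ for the standard Gaussian tuple.

*1.1.3. The weight.* Put $y_1=x$, $y_2=x^2-1$, $y_4=x^4-4x^2+2$ and $Y_{r,j}(X)=\operatorname{Tr}y_j(X_r)$. Let $\Gamma$ be the product over $r$ of the laws
$$\mathsf N\Big(0,\frac{2\sigma_r^2}{\beta}\Big)\otimes\mathsf N\Big(\frac{2\sigma_r^2}{\beta}-1,\frac{4+2\kappa_r}{\beta}\Big)\otimes\mathsf N\Big(\frac{2+\kappa_r}{\beta}-1,\frac8\beta\Big).\tag{1}$$
This is the known limit law of $Y(X)$ [2, 17]. Let $\Gamma_0$ be the case $\sigma_r=1$, $\kappa_r=0$, and let $L=d\Gamma/d\Gamma_0$.

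*1.1.4. Polynomials.* Let $p\in\mathcal A=\mathbb C\langle x_1,\dots,x_d\rangle$ be nonconstant and self-adjoint, with real coefficients if $\beta=1$. *Irreducible* means not a product of two nonconstant elements of $\mathcal A$.

We call $p$ *split* if it is not a constant plus a sum of commutators and, after an orthogonal change of variables, it is the sum of two nonconstant self-adjoint polynomials in disjoint sets of variables. The anticommutator $\frac12(x_1+x_2)^2-\frac12(x_1-x_2)^2$ is split.

Let $\Xi_I(X)$ be the multiset of eigenvalues of $p(X)$ in $I$. We say that $p$ is *universal on $I$* if for every smooth Wigner tuple $X$
$$\lim_{M\to\infty}\limsup_{N\to\infty}\sup_{|\phi|\le1}\Big|\mathbf E\,\phi(\Xi_I(X))-\mathbf E\big[(L(Y(G))\wedge M)\,\phi(\Xi_I(G))\big]\Big|=0.\tag{2}$$
The supremum is over all measurable $\phi$. The truncation is needed because $L(Y(G))$ need not be integrable.

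**Theorem 1.2.** *Let $E\in\mathbb R$ be such that $p-E$ is irreducible.*

*(i) There is $\delta=\delta(p,E)>0$ such that $p$ is universal on $[E-\delta,E+\delta]$.*

*(ii) If $I_N=[E-\delta_N,E+\delta_N]$ with $\delta_N\to0$, however slowly, then for every smooth Wigner tuple*
$$d_{\rm TV}\big(\Xi_{I_N}(X),\Xi_{I_N}(G)\big)\to0 .$$

Suppose $p$ is noncomposite, that is, not of the form $F(q)$ with $F\in\mathbb C[z]$ of degree at least $2$. By Volčič's theorem [20], the hypothesis then holds for all but finitely many $E$. Nothing is assumed about the density of states at $E$.

**Theorem 1.3.** *Every split polynomial, in particular the anticommutator, is universal on $\mathbb R$.*

**Corollary 1.4.** *In Theorems 1.2(i) and 1.3, a sequence of events has probability tending to $1$ for $\Xi_I(X)$ if and only if it does for $\Xi_I(G)$. If two smooth tuples $X,X'$ have the same parameters, then $d_{\rm TV}(\Xi_I(X),\Xi_I(X'))\to0$.*

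*Proof.* Both assertions follow from (2), because $L(Y(G))$ converges in law to a strictly positive variable. ∎

Some regularity of the entries is necessary, since discrete entries give a singular law. We do not treat reducible energies, and we leave open whether a general polynomial is universal on all of $\mathbb R$.

### 1.5. Comments on the proofs

*1.5.1.* Since Johansson's work [16], most proofs of universality have used an additive Gaussian component. Its absence for polynomials is the obstacle pointed out in [9] and [13]. We show that $p(X)$, after a modification away from $E$ if necessary, is close in total variation to a matrix that has such a component. The reverse heat flow of [10] acts on one entry at a time. We run a reverse heat flow on the whole matrix $p(X)$, using Voiculescu's conjugate variables [19] and a right inverse of the derivative of $p$. Our function spaces are modeled on those of free transport [8].

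*1.5.2.* Irreducibility was used in [13] to analyze the Dyson equation. Here it yields the right inverse, through Cohn's theory of modules over free algebras [6]. No local law for $p(X)$ is used.

*1.5.3.* Once Gaussian noise has been added, the law of the spectrum depends on the initial matrix only through a few traces. A related principle, for a single matrix near the GOE, appears in [5].

### 1.6. Outline

Section 2 fixes notation, and §3 studies traces. Sections 4 and 5 construct right inverses. Section 6 extracts the Gaussian component, and §7 reduces spectral statistics to traces. The theorems are proved in §8.

## 2. Notation

### 2.1. Basic notation

We write $\operatorname{tr}$ for the normalized trace, $\|\cdot\|$ for the operator norm, $\|\cdot\|_{\rm HS}$ for the Hilbert–Schmidt norm and $|\cdot|$ for Euclidean norms. Thus $|A|\le N\|A\|$ on $\mathcal H$. The derivative in the coordinate $\xi_a$ is $\nabla_a$. Divided differences are written $h[z_1,\dots,z_k]$. *With high probability* means with probability tending to $1$.

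Let $\mathbf s$ be a free standard semicircular family, and let $\tau(f)$ be the trace of $f(\mathbf s)$.

### 2.2. Smooth noncommutative functions

Tensors act and multiply by $(a\otimes b)\#W=aWb$ and $(a\otimes b)\#(a'\otimes b')=aa'\otimes b'b$. On a word $w$, put $\partial_rw=\sum_{w=ax_rb}a\otimes b$ and $\mathcal D_rw=\sum_{w=ax_rb}ba$. For a tuple $R=(R_r)$ of tensors, write $\partial f\#R=\sum_r\partial_rf\#R_r$.

Let $\|f\|_0$ be the supremum of $\|f(T)\|$ over tuples of self-adjoint operators of norm at most $4$. Define recursively
$$\|f\|_{k+1}=\|f\|_k+\sum_r\|\partial_rf\|_k,$$
where tensors carry the projective norm built from $\|\cdot\|_k$. These norms are submultiplicative. Let $\mathcal F$ and $\mathcal F_2$ be the completions of $\mathcal A$ and $\mathcal A\otimes\mathcal A$ in all of them.

An element of $\mathcal F$ is *hermitian* if $f=f^*$. A tensor is hermitian if it is fixed by $a\otimes b\mapsto b^*\otimes a^*$. For $\beta=1$ we also require real coefficients. A sequence indexed by $N$ is *bounded* if each of its norms is $O(1)$, and *tame* if each is at most $N^{o(1)}$.

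Two facts follow by induction on $k$.

* By Duhamel's formula, $\|e^{\mathrm ivf}\|_k\le(2+|v|\|f\|_k)^{C_k}$ for $f=f^*$. Fourier inversion therefore defines $h(f)\in\mathcal F$ for smooth $h$. For bounded $f$, each norm of $h(f)$ is controlled by finitely many derivatives of $h$. We have $\partial_rh(f)=h[f\otimes1,1\otimes f]\#\partial_rf$. Self-adjoint matrices over $\mathcal F$ have the same calculus.
* By Leibniz's rule, the $k$th norm of a product of $j$ factors is at most a sum of $(Cj)^{C_k}$ products of norms of the factors. In each, all but $C_k$ factors are measured in $\|\cdot\|_0$. In particular, $1-S$ is invertible in $\mathcal F_2$ when $\|S\|_0\le\frac12$.

### 2.3. Evaluation at matrices

Fix $\theta\in C_c^\infty(\mathbb R)$ with $|\theta|\le4$ and $\theta(z)=z$ on $[-3,3]$. By $f(X)$ we mean $f$ evaluated at $(\theta(X_r))_r$. At every $X$, its $k$th derivative in a direction $B$ is an integral of products $a_0Ba_1\cdots Ba_k$ with $\int\prod\|a_i\|\le C_k\|f\|_k$.

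A Wigner matrix satisfies $\Pr(\|X_r\|>5/2)=O(N^{-D})$ for every $D$ [3]. Off this event $\theta$ has no effect, and we omit the resulting negligible errors.

### 2.4. Divergences

Put $\partial^*R=\sum_r\partial_r^*R_r$, where
$$\partial_r^*(a\otimes b)=bx_ra-b\,(\tau\otimes1)(\partial_ra)-(1\otimes\tau)(\partial_rb)\,a.\tag{3}$$
The Schwinger–Dyson equation $\tau(x_rf)=\tau\otimes\tau(\partial_rf)$ gives
$$\tau(f\,\partial^*R)=\tau\otimes\tau(\partial f\#R).\tag{4}$$

For a vector field $V$ in Gaussian variables, let $\operatorname{Div}V=\langle G,V\rangle-\operatorname{div}V$. This is the adjoint of $\nabla$. Define $\operatorname{Div}R\in\mathcal H$ by $\langle\operatorname{Div}R,B\rangle=\operatorname{Div}(R\#B)$. We have
$$\sum_aB_aAB_a=\operatorname{tr}A+\mathbf 1_{\beta=1}A^{\mathsf T}/N.$$
Consequently $\operatorname{Div}R$ is given by (3) with $\operatorname{tr}$ in place of $\tau$, up to an error of operator norm $O(\|R\|_1/N)$.

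### 2.5. Facts from free probability

* Every self-adjoint element of $C^*(\mathbf s)$ has connected spectrum [14].
* If $f=\sum f_k$ is the decomposition by Wick degree, then $\sum_r\|\partial_rf\|_{L^2}^2=\sum k\|f_k\|_{L^2}^2$. Bożejko's inequality [4] states that $\|f_k(\mathbf s)\|\le(k+1)\|f_k\|_{L^2}$.
* The law of a nonconstant self-adjoint polynomial in $\mathbf s$ has no atoms and has an algebraic Stieltjes transform [18]. Hence its distribution function is Hölder continuous and has a Puiseux expansion on each side of every point.

## 3. Traces of smooth functions

**Proposition 3.1.** *There are absolute constants $k_0$ and $\epsilon_0>0$ such that the following hold for every Wigner tuple $X$, smooth or not.*

*(a) $\|\operatorname{Tr}f(X)-N\tau(f)\|_{L^2}\le C\|f\|_{k_0}$.*

*(b) If $g$ is hermitian and $g(\mathbf s)=0$, then $\mathbf E\operatorname{Tr}g(X)^6\le C\|g\|_{k_0}^6N^{-1/6}$.*

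*(c) Suppose the parameters converge to limits with $\sigma_r>0$ and $\kappa_r>-2$, and define $L$ from the limits. Let $\Lambda=N^{\epsilon_0}$ and $Z=(\operatorname{Tr}f_k)_{k\le K}$, where the $f_k$ are hermitian and $K,\|f_k\|_{k_0}\le\Lambda$. Then, uniformly over $\Lambda$-Lipschitz $F$ with $|F|\le1$,*
$$\mathbf EF(Z(X))-\mathbf E\big[(L(Y(G))\wedge M)F(Z(G))\big]\to0$$
*as $N\to\infty$ and then $M\to\infty$.*

The proof combines an interpolation between dimensions, in the spirit of [7], with the cumulant expansion [17] and Stein's method.

### 3.2. Gaussian matrices

Consider the tuple $\sqrt v\,G^{(2N)}+\sqrt{1-v}\,(G\oplus G')$ of size $2N$. Its norms are below $3$ outside a negligible event. Write $\Sigma=I\oplus(-I)$ and $\partial_r\mathcal D_rf=\sum b\otimes b'$. By integration by parts, the $v$-derivative of $\mathbf E\operatorname{tr}f$ is
$$-\frac12\sum_r\sum\mathbf E\Big[\operatorname{tr}(\Sigma b)\operatorname{tr}(\Sigma b')+\frac{\mathbf 1_{\beta=1}}{2N}\operatorname{tr}(\Sigma b^{\mathsf T}\Sigma b')\Big].$$
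Exchanging the two blocks shows that $\mathbf E\operatorname{tr}(\Sigma b)=0$. The first term is therefore $O(N^{-2})$, by the Poincaré inequality. Summing over $N,2N,4N,\dots$ and using asymptotic freeness gives
$$\mathbf E\operatorname{tr}f=\tau(f)+O(\|f\|_3/N),$$
for $G$ and for all the interpolating tuples.

Now take $f=g^6$ as in (b). Each product in the second term contains an undifferentiated factor $g$, and $\mathbf E\operatorname{tr}g^2=O(\|g\|_3^2/N)$. The same summation gives $\mathbf E\operatorname{tr}g(G)^6=O(\|g\|_3^6N^{-3/2})$.

### 3.3. Diagonal entries

The cumulant expansion reads
$$\mathbf E(\xi_a-\nabla_a)\Psi=\begin{cases}(\sigma^2-1)\mathbf E\nabla_a\Psi+O(\sup|\nabla_a^2\Psi|)&a\text{ diagonal},\\[2pt] \frac12\mathbf E\xi_a^3\,\mathbf E\nabla_a^2\Psi+\frac\kappa6\mathbf E\nabla_a^3\Psi+O(\sup|\nabla_a^4\Psi|)&\text{otherwise.}\end{cases}\tag{5}$$
Let $\mathcal N=\sum_a(\xi_a-\nabla_a)\nabla_a$ and $X^v=e^{-v}X+\sqrt{1-e^{-2v}}\,G$. Then $\frac d{dv}\mathbf E\Phi(X^v)=-\mathbf E\,\mathcal N\Phi(X^v)$. At $v=10\log N$ we may replace $X^v$ by $G$ with negligible error.

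Take $\Phi=|f(X)_{kk}-\tau(f)|^2$ with $\|f\|_5\le1$. For a coordinate $a$ at position $(i,l)$, each term of $\nabla_a^jf_{kk}$ is bounded by $CN^{-j/2}(|u_i|+|u_l|)(|u'_i|+|u'_l|)$ for some unit vectors $u,u'$. Thus $\sum_a|\nabla_a^j\Phi|\le CN^{1-j/2}$ for $j=3,4$, and the diagonal sum for $j=2$ is $O(1/N)$. By (5), $\mathbf E\,\mathcal N\Phi=O(N^{-1/2})$.

In the Gaussian case, $\mathbf E\Phi=O(1/N)$ by §3.2, invariance and the Poincaré inequality. Therefore
$$\mathbf E|f(X)_{kk}-\tau(f)|\le C\|f\|_5N^{-1/5}.\tag{6}$$

### 3.4. An integration by parts formula

For $j\in\{1,2,4\}$ put
$$c_{r,j}(f)=\tau^{\otimes j}(\partial_r^{j-1}\mathcal D_rf)=j^{-1}\tau\big(y_j'(x_r)\,\mathcal D_rf\big).$$
Both expressions give the Wick coefficient of $x_r^{j-1}$ in $\mathcal D_rf$. In particular, $c_{r,j}(y_{j'}(x_{r'}))=j\delta_{rr'}\delta_{jj'}$.

Let $H$ be a function of $Z$ whose derivatives of orders $0$ through $4$ are at most $\Lambda^C$. Put $H_{r,j}=\sum_kc_{r,j}(f_k)\,\partial H/\partial Z_k$. Let $U=\operatorname{Tr}f$ and $c_{r,j}=c_{r,j}(f)$. We claim that
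$$\begin{aligned}\mathbf E[H\,\mathcal NU-\langle\nabla U,\nabla H\rangle]=\sum_r\mathbf E\Big[&\tfrac{2(\sigma_r^2-1)}\beta(c_{r,2}H+c_{r,1}H_{r,1})\\&+\tfrac{\kappa_r}\beta(c_{r,4}H+c_{r,2}H_{r,2})\Big]+O(\Lambda^C\|f\|_{k_0}N^{-1/5}).\end{aligned}\tag{7}$$
The factor $\Lambda^C$ is absent if $H=1$.

Apply (5) to $\Psi=H\nabla_aU$ and sum over $a$. We suppress the factor $\Lambda^C\|f\|_{k_0}$. The remainders total $O(N^{-1/2})$. At an off-diagonal position $(i,l)$, a term with $j$ derivatives in all is $N^{-j/2}$ times a product of $j$ matrix entries with indices in $\{i,l\}$. The number of off-diagonal entries has the parity of $j$.

Products with at least two off-diagonal entries sum to $O(N)$, by Cauchy–Schwarz. Products with exactly one have the form $\sum_{i<l}u_iu'_lA_{il}$ with bounded $u_i$, $u_l'$ and $\|A\|$. Cutting the triangle into dyadic rectangles bounds this by $O(N\log N)$.

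So the third order terms are negligible, and in fourth order only products of diagonal entries matter. By (6) we may substitute
$$\nabla_a^2U\to\frac{2c_{r,2}}{\beta N},\qquad\nabla_a^4U\to\frac{12c_{r,4}}{(\beta N)^2},$$
replace odd derivatives by $0$, and do likewise for the $Z_k$. Each matrix has $\beta N(N-1)/2$ off-diagonal coordinates, which gives the $\kappa_r$ term. For diagonal $a$ we substitute $\nabla_aU\to\sqrt{2/(\beta N)}\,c_{r,1}$ and $\nabla_a^2U\to2c_{r,2}/(\beta N)$, which gives the other term.

### 3.5. Proof of (a) and (b)

Integrate (7), with $H=1$, along $X^v$. There $\sigma_r^2-1$ and $\kappa_r$ decay exponentially. The difference $\mathbf EU(X)-\mathbf EU(G)$ is thus $O(\|f\|_{k_0})$. It is $O(\|f\|_{k_0}N^{-1/6})$ if all $c_{r,j}(f)$ vanish, as they do for $f=g^6$, since four derivatives leave a factor $g$ untouched. With §3.2, this proves (b) and bounds the mean in (a).

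The Efron–Stein inequality bounds the variance, because $|\nabla U|\le C\|f\|_1$ and $|\nabla_a^2U|\le C\|f\|_2/N$.

### 3.6. Proof of (c)

Mollify $F$ at scale $\Lambda^{-3}$, which changes it by $O(1/\Lambda)$. Put
$$\tilde f_k=f_k-\sum_{r,j}j^{-1}c_{r,j}(f_k)\,y_j(x_r),\qquad\tilde Z_k=\operatorname{Tr}\tilde f_k .$$
All $c_{r,j}(\tilde f_k)$ vanish, and $F(Z)=\tilde F(Y,\tilde Z)$, where each derivative of $\tilde F$ is at most a power of $\Lambda$. Below, $\approx$ denotes an error $O(\Lambda^CN^{-1/6})$. This is $o(1)$ for small $\epsilon_0$.

With $m_1=0$ and $m_2=m_4=2/\beta-1$, direct calculation gives
$$\mathcal NY_{r,j}=j(Y_{r,j}-m_j)+O\big((Y_{r,1}^2+|Y_{r,2}|)/N\big).\tag{8}$$
Also $\langle\nabla Y_{r,j},\nabla\operatorname{Tr}f\rangle=\frac2\beta\operatorname{tr}(y_j'(X_r)\mathcal D_rf)\approx\frac{2j}\beta c_{r,j}(f)$. For $U=Y_{r,j}$ and $H=H(Y,\tilde Z)$, formula (7) now becomes
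$$\mathbf E[(Y_{r,j}-m_{r,j})H]\approx v_{r,j}\,\mathbf E[\partial H/\partial Y_{r,j}],$$
where $m_{r,j}$ and $v_{r,j}$ are the means and variances in (1).

Solve Stein's equation for $\Gamma$ in the variable $y$, by integrating the Ornstein–Uhlenbeck semigroup applied to $\tilde F(\cdot,z)$. The $y$-derivatives of the solution are admissible choices of $H$. Hence
$$\mathbf E\tilde F(Y,\tilde Z)\approx\mathbf E\bar F(\tilde Z),\qquad\bar F(z)=\int\tilde F(y,z)\,\Gamma(dy).\tag{9}$$

Next take $U=\tilde Z_k$ and $H=\partial\bar F/\partial z_k$ in (7), and sum over $k$. This gives $\mathbf E\,\mathcal N\bar F(\tilde Z)=O(\Lambda^CN^{-1/5})$ along $X^v$, so $\mathbf E\bar F(\tilde Z(X))\approx\mathbf E\bar F(\tilde Z(G))$.

Finally, apply (9) to $G$ and to $w(y)\tilde F(y,z)$, with fixed $w\in C_c^\infty$. We obtain
$$\big|\mathbf EF(Z(X))-\mathbf E[w(Y(G))F(Z(G))]\big|\le\int|L-w|\,d\Gamma_0+o(1).$$
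Since $Y(G)$ converges in law to $\Gamma_0$, we may let $w$ approximate $L\wedge M$. ∎

## 4. A local right inverse for irreducible polynomials

**Proposition 4.1.** *Let $p-E$ be irreducible. There are $\delta>0$, a smooth $\eta:\mathbb R\to[0,1]$ vanishing on $[E-2\delta,E+2\delta]$, and hermitian $R'_1,\dots,R'_d,R''\in\mathcal F_2$, all independent of $N$, such that*
$$\partial p\#R'+(\eta(p)\otimes\eta(p))\#R''=1.\tag{10}$$
*The identity holds at $\mathbf s$. For any Wigner tuple $X$ it holds, with high probability, at all points within distance $2$ of $X$.*

Put $f=p-E$, and list the words $w_1,\dots,w_m$ of length less than $\deg p$. Consider the $(m+1)\times m$ matrix
$$T=\begin{bmatrix}fI_m\\ w_1\ \cdots\ w_m\end{bmatrix}.$$
The main point is that $T(\mathbf s)$ is bounded below.

### 4.2. Algebra

Submodules of free $\mathcal A$-modules are free [6]. A finitely presented left module therefore has a characteristic $\chi(\mathcal A^n/\mathcal K)=n-\operatorname{rank}\mathcal K$. Its finitely generated submodules are finitely presented, and $\chi$ is additive in exact sequences. All modules below are finitely presented.

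Let $\mathcal S=\mathcal A/\mathcal Af$. A quotient $\mathcal A/\mathcal K$ of $\mathcal S$ has $\chi\le0$, with equality only if $\mathcal K$ is principal. By irreducibility, $\mathcal K$ is then $\mathcal Af$ or $\mathcal A$. Applying this to the image and the cokernel shows that every nonzero endomorphism of $\mathcal S$ is invertible.

An endomorphism sends $1$ to some $g$ with $fg\in\mathcal Af$. If $\deg g\ge\deg f$, comparison of leading forms shows that the leading form of $g$ is a left multiple of that of $f$. So we may reduce to $\deg g<\deg f$. Thus $\operatorname{End}\mathcal S$ is a finite-dimensional division algebra, and it equals $\mathbb C$.

The rows of $T$ present the module $\mathcal M=\mathcal S^m/\mathcal A(w_1,\dots,w_m)$. *Every nonzero quotient of $\mathcal M$ has $\chi<0$.* Indeed, filter such a quotient by the images of $\mathcal S^j$, $j\le m$. If $\chi\ge0$, each successive quotient is $0$ or $\mathcal S$. This gives a nonzero map $\mathcal S^m\to\mathcal S$ killing $(w_1,\dots,w_m)$. Then $\sum c_iw_i\in\mathcal Af$ for scalars $c_i$ not all zero, which is impossible by degree.

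By the linearization trick, which adds one generator and one relation at a time, $\mathcal M$ is presented by an $(n+1)\times n$ pencil $J=J_0+\sum_{r\ge1}J_rx_r$. Choose $n$ minimal. We claim that
$$\dim\sum_{r\ge0}J_rV\ge\dim V+1\quad\text{for every subspace }0\ne V\subset\mathbb C^n.\tag{11}$$
Otherwise, after changes of basis, $J=\left[\begin{smallmatrix}J'&*\\0&J''\end{smallmatrix}\right]$ with $J'$ square. The quotient of $\mathcal M$ presented by $J'$ has $\chi\ge0$, so it vanishes. Hence $J'$ has a left inverse, which is two-sided because matrix evaluations separate $\mathcal A$. But then $J''$ presents $\mathcal M$, contradicting minimality.

Since $J$ and $T$ present the same module, there are polynomial matrices with $JA_1=A_2T$ and $I=A_3A_1+A_4T$. It therefore suffices to bound $J(\mathbf s)$ below. If $n=0$ there is nothing to prove.

### 4.3. A volume estimate

Let $G$ be a GUE tuple. Regard a vector in $\mathbb C^n\otimes\mathbb C^N$ as an $n\times N$ matrix $v$, so that $J(G)v=J_0v+\sum J_rvG_r^{\mathsf T}$. For $\frac12\le\|v\|_{\rm HS}\le2$ and small $\alpha>0$, let $\Omega_v$ be the event
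$$\max_r\|G_r\|\le3,\qquad\|J(G)v\|_{\rm HS}\le C\alpha.$$
Put $Q=vv^*$. Let $q_j$, $\mu_j$ and $\nu_j$ be the decreasing eigenvalues of $Q$, $\sum_{r\ge1}J_rQJ_r^*$ and $\sum_{r\ge0}J_rQJ_r^*$.

The matrix $Q$ dominates $q_j$ times a projection of rank $j$. So (11) and compactness of the Grassmannians give $\nu_{j+1}\ge cq_j$ for $j\le n$, and hence $\nu_1\ge c$. If $\Omega_v$ is nonempty, then
$$J_0QJ_0^*\le C\Big(\sum_{r\ge1}J_rQJ_r^*+\alpha^2\Big),$$
so $\nu_j\le C(\mu_j+\alpha^2)$.

Restricted to the orthogonal complement of the rows of $v$, the matrix $J(G)v$ has $N-n$ independent complex Gaussian columns with covariance $N^{-1}\sum_{r\ge1}J_rQJ_r^*$. Thus
$$\Pr(\Omega_v)\le\prod_{j=1}^{n+1}\Big(\frac{C\alpha^2}{\mu_j+\alpha^2}\Big)^{N-n}\le C^N\alpha^{2(n+1)(N-n)}(\det Q)^{-(N-n)}.$$
By Wishart's formula, Lebesgue measure in $v$ maps to $c_N(\det Q)^{N-n}dQ$ with $c_N\le C^NN^{-nN}$. A ball of radius $\alpha$ has volume at least $c^NN^{-nN}\alpha^{2nN}$.

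If $\max\|G_r\|\le3$ and $\|J(G)v_0\|_{\rm HS}\le\alpha$ for a unit vector $v_0$, then $\Omega_v$ occurs throughout the $\alpha$-ball around $v_0$. By Fubini's theorem this has probability at most $C^N\alpha^{2N-2n(n+1)}$, which tends to $0$ for small fixed $\alpha$. Asymptotic freeness and faithfulness of $\tau$ give $J(\mathbf s)^*J(\mathbf s)\ge\alpha^2$.

### 4.4. Construction of the inverse

We now have $T^*T\ge3c$ at $\mathbf s$, for some $c>0$. Take a smooth $h\ge0$ equal to $1$ on $[0,2c]$ and to $0$ on $[3c,\infty)$. Proposition 3.1(b), applied to $g=\sum_ih(T^*T)_{ii}$, shows that $T^*T\ge2c$ at $X$ with high probability. Then $T^*T\ge c$ within distance $2$ of $X$. The identities below hold wherever $T^*T\ge c$.

By functional calculus, $T$ has there a left inverse with entries in $\mathcal F$. That is, there are $g_i,\Theta_{ij}\in\mathcal F$ with
$$g_iw_j=\delta_{ij}-\Theta_{ij}f,\qquad w_j^*g_i^*=\delta_{ij}-f\Theta_{ij}^*.$$
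Let $\mathcal I$ be the right ideal of $\mathcal F_2$ generated by the $\partial_rp$. It contains
$$p\otimes1-1\otimes p=\sum_r\partial_rp\#(x_r\otimes1-1\otimes x_r),\tag{12}$$
and hence $h(p)\otimes1-1\otimes h(p)$ for every smooth $h$.

Each $\partial_rp$ is a linear combination of the tensors $w_i^*\otimes w_j$. Choose one with a nonzero coefficient, and multiply $\partial_rp$ on the right by $g_i^*\otimes g_j$. Together with (12), this gives $1\equiv(f\otimes1)\#S$ modulo $\mathcal I$, for some $S\in\mathcal F_2$.

Choose $\delta$ with $3\delta\|S\|_0\le\frac12$. Choose $\eta$ as in the statement and equal to $1$ outside $[E-3\delta,E+3\delta]$. Writing $\eta$ for $\eta(p)$, we have
$$f\otimes1\equiv(\eta\otimes\eta)\#(f\otimes1)+f(1-\eta^2)\otimes1\pmod{\mathcal I}.$$
The last term has norm $\|\cdot\|_0$ at most $3\delta$. So $1-(f(1-\eta^2)\otimes1)\#S$ is invertible, and it lies in $\mathcal I+(\eta\otimes\eta)\#\mathcal F_2$. Multiplying by its inverse and taking hermitian parts gives (10). ∎

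## 5. A global right inverse for split polynomials

**Proposition 5.1.** *Let $p$ be split. Let $X=\sqrt{1-t}\,A+\sqrt t\,G$, where $A$ is a Wigner tuple independent of $G$, $t\to0$ and $t=N^{-o(1)}$. There is a tame hermitian $R$, not depending on the law of $A$, such that with high probability $1-\partial p\#R$, evaluated at $X$, has norm at most $N^{-1/3}$ as an operator on $\mathcal H$.*

Write $p=p_1+p_2$ and $P_j=p_j(X)$. We first show that the pair $P_1,P_2$ is a quantum expander (cf. [15]).

### 5.2. Expansion

Put $D=\deg p_2$ and $\upsilon=t^D$. By §2.5 and Proposition 3.1(a), there is $\ell=t^C$ such that, with high probability, each interval of length $\ell$ contains at most $\upsilon^2N$ eigenvalues of $P_1$. Condition on $A$ and on the Gaussian matrices entering $P_1$. After the orthogonal change of variables, those entering $P_2$ are independent of these.

Fix a projection $\Pi\in\mathcal H$ of rank $k\le N/2$, and work in a basis diagonalizing it. For $i\ne l$, the self-avoiding paths of length $D$ from $i$ to $l$ contribute distinct Hermite polynomials to $(P_2)_{il}$. Hence $\mathbf E|(P_2)_{il}|^2\ge c\upsilon/N$. After truncation by $\theta$, the function $\|[P_2,\Pi]\|_{\rm HS}$ is $C/\sqrt N$-Lipschitz. Gaussian concentration gives
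$$\Pr\big(\|[P_2,\Pi]\|_{\rm HS}^2\le c\upsilon k\big)\le e^{-c\upsilon kN}.$$

Each grid of mesh $\ell$ divides the eigenvectors of $P_1$ into blocks, and at most $N+1$ divisions arise. A block-diagonal projection of rank $k$ is $VV^*$, with each column of $V$ supported in one block. These projections have a $C\upsilon\sqrt k$-net of cardinality at most
$$\exp\big(Ck\log N+C\upsilon^2kN\log(3/\upsilon)\big).$$
By a union bound, with high probability all of them satisfy $\|[P_2,\Pi]\|^2_{\rm HS}\ge c\upsilon k$.

For arbitrary $\Pi$, average over translates of the grid. The squared distance from $\Pi$ to its block-diagonal part has average at most $\sqrt k\,\|[P_1,\Pi]\|_{\rm HS}/\ell$. A nearest projection of rank $k$ to that part can be chosen block-diagonal. So if $\|[P_1,\Pi]\|_{\rm HS}\le\ell\upsilon^2\sqrt k$, then $\Pi$ is within $2\upsilon\sqrt k$ of a block-diagonal projection. In all cases,
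$$\sum_j\|[P_j,\Pi]\|^2_{\rm HS}\ge\gamma k,\qquad\gamma=\ell^2\upsilon^4=N^{-o(1)}.$$

For traceless $Q\in\mathcal H$, apply Cheeger's inequality to the graph with weights $\sum_j|(P_j)_{il}|^2$ in an eigenbasis of $Q$. Its degrees are bounded, so
$$\sum_j\|[P_j,Q]\|_{\rm HS}^2\ge c\gamma^2\|Q\|_{\rm HS}^2.\tag{13}$$

### 5.3. Construction of the inverse

For a small constant $\alpha>0$, let
$$\Phi=\frac14\sum_{j=1,2}\sum_\pm e^{\pm\mathrm i\alpha p_j}\otimes e^{\mp\mathrm i\alpha p_j}.$$
Applying (12) to $p_1$ and to $p_2$ shows that $\Phi\in1+\mathcal I$. On $\mathcal H$, the operator $\Phi$ is positive and fixes $I$. By (13) it has a spectral gap $c\gamma^2$. For $n=\lceil\gamma^{-2}\log^2N\rceil$, the power $\Phi^n$ is therefore within $1/N$ of $Q\mapsto(\operatorname{tr}Q)I$.

Some $\mathcal D_rp$ is nonzero, because $p$ is not a constant plus commutators. Put
$$S=\frac{\sum_r\partial_rp\#(\mathcal D_rp\otimes1+1\otimes\mathcal D_rp)}{2\sum_r\tau((\mathcal D_rp)^2)}\in\mathcal I .$$
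By Proposition 3.1(a), $|\operatorname{tr}(S\#I)-1|\le N^{-1/2}$ with high probability. Hence $\Phi^n\#(1-S)\#\Phi^n$ has norm $O(N^{-1/2})$.

By telescoping, this tensor equals $1-\partial p\#R$. The tuple $R$ is tame by §2.2, since $\Phi$ is an average of tensors of unitaries and $n=N^{o(1)}$. Take its hermitian part. ∎

## 6. The hidden Gaussian component

In this section $X$ is a Wigner tuple some of whose members are standard Gaussian. Tuples of tensors, divergences and gradients refer to those members only.

**Proposition 6.1.** *Let $P\in\mathcal F$ be bounded and hermitian. Suppose that $R$ is tame and hermitian and that, with high probability,*
$$\|1-\partial P\#R\|_{\mathcal H\to\mathcal H}\le N^{-1/3}\quad\text{at }X.\tag{14}$$
*Fix $\epsilon>0$ and put $u_0=N^{-\epsilon}$. There is a hermitian $P'\in\mathcal F$, depending only on $P$, $R$, $\epsilon$ and $N$, such that $\|P'-P\|_k\to0$ for every $k$ and*
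$$d_{\rm TV}\big(P(X),\,P'(X)+\sqrt{2u_0}\,W\big)\to0,$$
*where $W$ is an independent GOE or GUE matrix.*

*Proof.* Put $\mathcal E=1-\partial P\#R$. Let $\Omega$ be the set where (14) holds and all $\|X_r\|\le5/2$, and let $\zeta=(1-\operatorname{dist}(\cdot,\Omega))_+$. By tameness, $\|\mathcal E\|\le2N^{-1/3}$ near $\operatorname{supp}\zeta$. Replace $R$ by $R\#\sum_{j<40}\mathcal E^j$, which replaces $\mathcal E$ by $\mathcal E^{40}$. Now $\mathcal E$ and all $\nabla_a\mathcal E$ have norm at most $N^{-11}$ on $\operatorname{supp}\zeta$.

Solve the following equations in formal power series in $u$:
$$P_0=P,\qquad\frac d{du}P_u=-\partial^*R_u,\qquad R_u=R\#\big(1+(\partial P_u-\partial P)\#R\big)^{-1}.$$
The coefficients of $P_u$ up to order $j$ determine those of $R_u$ up to order $j$, and these determine the next coefficient of $P_u$. All coefficients are tame and hermitian.

Truncate $R_u$ at order $m=\lceil11/\epsilon\rceil$ and $P_u$ at order $m+1$. Then $\frac d{du}P_u=-\partial^*R_u$ still holds exactly, and for $u\le u_0$,
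$$\partial P_u\#R_u=1-\mathcal E\#S_u+u^{m+1}S_u'$$
with $S_u,S_u'$ uniformly tame. Put $P'=P_{u_0}$.

On $\operatorname{supp}\zeta$, the operator $\hat R_u=R_u(\partial P_u\#R_u)^{-1}$ is an exact right inverse of the derivative of $P_u$. The difference $\hat R_u-R_u$ and its first derivatives are $O(N^{-10})$, so its divergence is negligible. By §2.4 and Proposition 3.1(a),
$$\mathbf E\,\zeta\,|\operatorname{Div}\hat R_u-\partial^*R_u|\le N\cdot N^{-1+o(1)}=N^{o(1)}.$$

Let $\phi$ be continuous on $\mathcal H$ with $|\phi|\le1$. Put $\psi_u(A)=\mathbf E\phi(A+\sqrt{2u}\,W)$. Then $\frac d{du}\psi_u=\Delta\psi_u$ and $|\nabla\psi_u|\le u^{-1/2}$. The derivative of $(\nabla_a\psi_u)(P_u)$ along $\hat R_uB_a$ is $(\nabla_a^2\psi_u)(P_u)$. Gaussian integration by parts therefore gives
$$\frac d{du}\mathbf E\,\zeta\psi_u(P_u)=\mathbf E\big\langle(\nabla\psi_u)(P_u),\ \zeta(\operatorname{Div}\hat R_u-\partial^*R_u)-\hat R_u^*\nabla\zeta\big\rangle=O(N^{o(1)}u^{-1/2}).$$
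The integral over $[0,u_0]$ tends to $0$ uniformly in $\phi$, and $\mathbf E\zeta\to1$. ∎

## 7. Reduction to traces

Let $P'\in\mathcal F$ be bounded and hermitian, and let $\mu$ be the law of $P'(\mathbf s)$. Its support is an interval $I_\mu$, by §2.5. We assume that the length of $I_\mu$ is bounded below.

**Proposition 7.1.** *Let $u_0=N^{-\epsilon}$, with $\epsilon$ a small absolute constant. There is a vector of traces $Z$ as in Proposition 3.1(c) with the following property. Let $\phi$ be a conjugation-invariant function on $\mathcal H$ with $|\phi|\le1$, and let $\psi(A)=\mathbf E\phi(A+\sqrt{2u_0}\,W)$. Then there is a $\Lambda$-Lipschitz $F$ with $|F|\le1$ such that, for every Wigner tuple $X$,*
$$|\psi(P'(X))-F(Z(X))|\le N^{-2}$$
*on an event of high probability that does not depend on $\phi$.*

### 7.2. A lower bound on the mass of intervals

Fix $z\in I_\mu$ and $0<\ell\le1$. Put $H=\int((z'-z)^2+\ell^2)^{-1}\mu(dz')$. We claim that
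$$H\ge c\ell^{-1/2},\qquad\mu([z-\ell,z+\ell])\ge c\ell^6.\tag{15}$$

The proof is a De Giorgi iteration. Split $g\in\mathcal F$ at Wick degree $n$. Bożejko's inequality, in dual form, gives the Nash inequality
$$\|g\|_{L^2}^2\le Cn^3\|g\|_{L^1}^2+n^{-1}\sum_r\|\partial_rg\|_{L^2}^2 .$$
Since $P'$ is bounded, we also have $\|\partial_rh(P')\|_{L^2}^2\le C\iint h[z_1,z_2]^2\,d\mu\,d\mu$.

Let $I_k$ be the interval with center $z$ and radius $(1+2^{-k})\ell/2$, and let $m_k=\mu(I_k)$. Take $0\le h\le1$ supported in $I_k$, equal to $1$ on $I_{k+1}$, with $|h'|\le C2^k/\ell$. The double integral is at most $C4^kHm_k$. Choosing $n=\lceil(4^kH/m_k)^{1/4}\rceil$ gives
$$H^3m_{k+1}\le C\,4^{3k/4}(H^3m_k)^{5/4}.$$
If $H^3m_0$ were below a small constant, this would force $m_k\to0$. That is impossible, because $z\in\operatorname{supp}\mu$. So $H^3m_0\ge c$. Since $m_0\le2\ell^2H$ and $H\le\ell^{-2}$, (15) follows.

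### 7.3. Coarse location of the eigenvalues

Let $\gamma_1,\dots,\gamma_N$ be the $N$-quantiles of $\mu$, and let
$$\mathcal B(\omega)=\{\lambda\in\mathbb R^N:\max_i|\lambda_i-\gamma_i|\le\omega\}.$$
Take $\omega=N^{-c_1}$, with $c_1$ a small absolute constant.

Proposition 3.1(b) shows that with high probability no eigenvalue of $P'(X)$ is farther than $\omega/10$ from $I_\mu$. Apply Proposition 3.1(a) to $O(1/\omega)$ step functions smoothed at scale $\omega/10$. With high probability, their normalized traces are all within $N^{-1/2}\ll\omega^6$ of their $\mu$-integrals. By (15), the ordered spectrum then lies in $\mathcal B(\omega)$.

From now on $\ell=u_0^6$, $K=\lceil\ell^{-2}\rceil$, and $\epsilon$ is small compared with $c_1$ and $\epsilon_0$.

### 7.4. The gradient of $\psi$

Regard $\psi$ as a function of the eigenvalues. Fix $\lambda\in\mathcal B(K^{-2})$ with distinct coordinates, and put $g(\lambda_i)=\partial\psi/\partial\lambda_i$. For a set $S$ of indices, write $g[S]$ for the divided difference at $(\lambda_i)_{i\in S}$. We claim that for all $k\le N$
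$$\sum_{|S|=k}g[S]^2\le\frac{(N/u_0)^k}{(k-1)!}.\tag{16}$$

Hermite expansion gives $\|\nabla^k\psi\|_{\rm HS}^2\le k!\,(2u_0)^{-k}$ on $\mathcal H$. For $k\ge3$, arrange $S$ in a cycle, and add real symmetric entries $b_1,\dots,b_k$ to $\operatorname{diag}(\lambda)$ along its edges. Modulo the squares $b_j^2$, the characteristic polynomial of this block is $\prod_{i\in S}(z-\lambda_i)-2b_1\cdots b_k$. So $\lambda_i$ moves by $2b_1\cdots b_k/\prod_{l\in S\setminus i}(\lambda_i-\lambda_l)$, and
$$\partial_{b_1}\cdots\partial_{b_k}\psi=2g[S].$$
Each $S$ thus accounts for $k!\,(k-1)!/2$ entries of $\nabla^k\psi$ equal to $2(\beta N)^{-k/2}g[S]$. This proves (16). The case $k=2$ follows in the same way from $\partial_b^2\psi=2g[S]$, and $k=1$ is immediate.

Let $z\in I_\mu$. By (15) and dyadic decomposition, some $\ell'\ge\ell$ satisfies $\mu([z-\ell',z+\ell'])\ge2\ell'^2/u_0^2$. So at least $N\ell'^2/u_0^2$ of the $\lambda_i$ lie within $2\ell'$ of $z$. By (16) and $\binom nk\ge(n/k)^k$, the mean of $g[S]^2$ over $k$-subsets of these points is at most $k(eu_0/\ell'^2)^k$.

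Consider the polynomial interpolating $g$ at all these points. Write it in Newton's form and average over their orderings. On the complex disc of radius $4\ell'$ about $z$, it is bounded by
$$\sum_{k\ge1}\sqrt k\,(eu_0/\ell'^2)^{k/2}(6\ell')^{k-1}\le1/\ell .$$
Cauchy's estimates and a partition of unity at scale $\ell$ extend $g$ to a function with $\|g\|_{C^k}\le C_k\ell^{-k-1}$ for all $k$. By Jackson's theorem, on the $K^{-2}$-neighborhood of $I_\mu$ this function is within $N^{-3}$ of a polynomial of degree less than $K$.

Let $q_0,\dots,q_{K-1}$ be the orthonormal polynomials of $\mu$. Let $h_j$ be primitives of the $q_j$ that vanish at a point of $I_\mu$, and put $Z_j(\lambda)=\sum_ih_j(\lambda_i)$. Expanding the approximating polynomial in the $q_j$ gives
$$|\nabla\psi(\lambda)\cdot v|\le K\,|DZ(\lambda)v|+N^{-2}\|v\|_\infty\qquad(v\in\mathbb R^N).\tag{17}$$
By continuity this holds throughout $\mathcal B(K^{-2})$.

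Markov's polynomial inequality and (15) give $|q_j^{(k)}|\le C_kK^{6+2k}$ within $2K^{-2}$ of $I_\mu$. Cut off $h_j$ smoothly between distances $K^{-2}$ and $2K^{-2}$. Then $f_j=h_j(P')$ satisfies $\|f_j\|_{k_0}\le K^C\le\Lambda$.

### 7.5. End of the proof

Given $\lambda,\lambda'\in\mathcal B(\omega)$, we join them by a path along which $Z$ moves in a straight line. For $0\le v\le1$, put
$$\lambda_i(v)=(1-v)\lambda_i+v\lambda_i'+\sum_jb_j(v)q_j(\gamma_i),$$
and require $Z(\lambda(v))=(1-v)Z(\lambda)+vZ(\lambda')$.

For $|b|\le\sqrt\omega$, the point $\lambda(v)$ lies in $\mathcal B(K^{-2})$. The derivative of $Z/N$ in $b$ is the matrix
$$\frac1N\sum_iq_j(\lambda_i(v))\,q_l(\gamma_i)=\delta_{jl}+O(K^C\sqrt\omega).$$
At $b=0$, the equation for $Z/N$ fails by $O(K^C\omega)$. The contraction principle gives a unique solution with $|b|\le\sqrt\omega$. It vanishes at both endpoints, and implicit differentiation gives $\|\dot\lambda(v)\|_\infty\le1$. Integrating (17) yields
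$$|\psi(\lambda)-\psi(\lambda')|\le K|Z(\lambda)-Z(\lambda')|+N^{-2}.$$

Let $F(z)$ be $\inf_{\lambda\in\mathcal B(\omega)}\big(\psi(\lambda)+K|z-Z(\lambda)|\big)$, truncated to $[-1,1]$. By §7.3 it has the required property. ∎

## 8. Proofs of Theorems 1.2 and 1.3

### 8.1. A Gaussian component in the entries

We first apply the reverse heat flow of [10]. For an entry density $\rho$ of variance $v$, and $m\ge2$, put
$$\rho_t=\sum_{k<m}\frac{(-t/2)^k}{k!}\rho^{(2k)}.$$
This has mass $1$, mean $0$ and variance $v-t$. Differentiating in $t$ shows that $\|\rho_t*\mathsf N(0,t)-\rho\|_{L^1}=O(t^m)$. Also $(\rho_t)_-\le\rho\,|\rho_t/\rho-1|^m$, so every moment of the negative part is $O(t^m)$.

Normalize the positive part, and restore the mean and variance by an affine map. The resulting law, convolved with $\mathsf N(0,t)$, is within $O(t^{m-1})$ of $\rho$ in total variation. Its moments converge to those of $\rho$.

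Take $t=N^{-3/(m-1)}$ and let $m\to\infty$ slowly enough. Up to $o(1)$ in total variation, we may then assume that
$$X=\sqrt{1-t}\,A+\sqrt t\,G',\qquad t\to0,\quad t=N^{-o(1)}.$$
Here $G'$ is Gaussian, and $A$ is an independent Wigner tuple whose parameters converge to those of $X$. The tuple $G$ has the same form, with $A$ Gaussian.

### 8.2. Proof of Theorems 1.3 and 1.2(i)

We view functions of $X$ as functions of $(A,G')$. To justify the substitution, carry out §§4–5 with the radius $4$ of §2.2 replaced by $6$, which changes nothing there. Differentiating in $G'$ instead of $X$ multiplies a right inverse by $t^{-1/2}$, so it remains tame.

For Theorem 1.3, take $P=p$. Proposition 5.1 gives (14).

For Theorem 1.2(i), adjoin one more independent Gaussian matrix, with variable $x_0$, and take
$$P=p+\alpha\,\eta(p)\,x_0\,\eta(p),\qquad0<\alpha<\delta/4 .$$
The added term vanishes on the spectral subspace where $|p-E|\le2\delta$, and it has norm less than $\delta$. So $P$ and $p$ have the same eigenvalues in $[E-\delta,E+\delta]$.

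Use the tensors $R'$ in the variables $x_1,\dots,x_d$ and $R''/\alpha$ in $x_0$. By (10), applying $\partial P$ to this tuple gives $1+\alpha S$, with $S\in\mathcal F_2$ independent of $\alpha$ and $N$. This is invertible for small $\alpha$. Hence (14) holds, with zero on the left.

In both cases, apply Proposition 6.1 and then Proposition 7.1 to the enlarged Wigner tuple. For every function $\phi$ of the spectrum with $|\phi|\le1$, we get
$$\mathbf E\phi(P)=\mathbf EF(Z)+o(1),$$
uniformly in $\phi$. The objects $P'$, $Z$ and $F$ do not depend on the law of $A$. Proposition 3.1(c) now gives (2), with the weight evaluated at $Y(A)$ in the Gaussian model. By Proposition 3.1(a), $Y(A)-Y(G)$ is $O(\sqrt t)$ in $L^2$, so we may evaluate the weight at $Y(G)$ instead. ∎

### 8.3. Proof of Theorem 1.2(ii)

By part (i), it suffices to show that for $w\in C_c^\infty$, in the Gaussian model,
$$\sup_{|\phi|\le1}\Big|\mathbf E\Big[\Big(w(Y)-\int w\,d\Gamma_0\Big)\phi(\Xi_{I_N})\Big]\Big|\to0.\tag{18}$$
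We construct vector fields that move $Y$ and fix the eigenvalues near $E$.

Let $\mu$ now be the law of $p(\mathbf s)$. Take a smooth $\chi_0\ge0$ supported in $[E-2\delta,E+2\delta]$ and equal to $1$ near $E$. Apply (4) to $(z-p)^{-1}$ and $R'\#(\chi_0(p)\otimes\chi_0(p))$. By (10) and traciality,
$$\Big|\int\frac{\chi_0(x)\,\mu(dx)}{z-x}\Big|^2\le C\int\frac{\mu(dx)}{|z-x|}.$$
At $z=E+\mathrm i\ell$, this excludes $\mu([E-\ell,E+\ell])\asymp\ell^{\vartheta}$ with $\vartheta<1$. By §2.5, that mass is therefore $O(\ell)$.

Let $\chi_\ell$ be smooth bumps of width $\ell$, equal to $1$ near $E$. They tend to $0$ in $L^2(\mu)$. By the mass bound, their divided differences are bounded in $L^2(\mu\otimes\mu)$. These tend to $0$ almost everywhere, hence weakly. Given $\alpha>0$, Mazur's lemma provides a convex combination $\chi$, still equal to $1$ near $E$, for which both norms are at most $\alpha$.

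Fix $r$ and $j$. Let $v$ be the tuple with $\frac2\beta y_j'(x_r)$ in position $r$ and zeros elsewhere, so that $\nabla Y_{r,j}=v/N$. Put
$$v'=R'\#\big(\chi(p)\,(\partial p\#v)\,\chi(p)\big).$$
By Leibniz's rule, $v'$ and $\partial v'$ have $L^2$ norms $O(\alpha)$ at $\mathbf s$. The Gaussian inequality $\mathbf E(\operatorname{Div}V)^2\le\mathbf E|V|^2+\mathbf E\|\nabla V\|_{\rm HS}^2$ shows that both $v'/N$ and its divergence have $L^2$ norms $O(\alpha)+o(1)$.

Wherever (10) holds, the field $V=(v-v')/N$ annihilates $\operatorname{Tr}h(p)$ for every smooth $h$ supported in a fixed small neighborhood of $E$. For large $N$, these traces determine $\Xi_{I_N}$. Let $\zeta$ be a cutoff as in §6, supported where (10) holds. By approximation with smooth functions of those traces,
$$\mathbf E\big[\phi(\Xi_{I_N})\operatorname{Div}(\zeta H(Y)V)\big]=0$$
for every bounded measurable $\phi$ and every bounded $H$ with bounded gradient. By (8), uniformly in $|\phi|\le1$,
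$$\mathbf E\Big[\phi(\Xi_{I_N})\Big((Y_{r,j}-m_j)H-\frac{2j}\beta\frac{\partial H}{\partial Y_{r,j}}\Big)\Big]=O(\alpha)+o(1).$$
Take for $H$ the derivatives of the solution of Stein's equation for $w$ and $\Gamma_0$, sum over $(r,j)$, and let $\alpha\to0$. This proves (18). ∎

## References

1. G. W. Anderson, *A local limit law for the empirical spectral distribution of the anticommutator of independent Wigner matrices*, Ann. Inst. H. Poincaré Probab. Statist. 51 (2015).
2. Z. D. Bai, J. Yao, *On the convergence of the spectral empirical process of Wigner matrices*, Bernoulli 11 (2005).
3. F. Benaych-Georges, A. Knowles, *Lectures on the local semicircle law for Wigner matrices*, arXiv:1601.04055.
4. M. Bożejko, *Ultracontractivity and strong Sobolev inequality for q-Ornstein–Uhlenbeck semigroup*, Infin. Dimens. Anal. Quantum Probab. Relat. Top. 2 (1999).
5. X. Chen, S. Li, *Low-degree hardness rules out eigenvalue tests but not eigenvector tests*, arXiv:2611.34728.
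6. P. M. Cohn, *Free Ideal Rings and Localization in General Rings*, Cambridge, 2006.
7. B. Collins, A. Guionnet, F. Parraud, *On the operator norm of non-commutative polynomials in deterministic matrices and iid GUE matrices*, Camb. J. Math. 10 (2022).
8. Y. Dabrowski, A. Guionnet, D. Shlyakhtenko, *Free transport for convex potentials*, New Zealand J. Math. 52 (2021).
9. L. Erdős, T. Krüger, Y. Nemish, *Local laws for polynomials of Wigner matrices*, J. Funct. Anal. 278 (2020).
10. L. Erdős, S. Péché, J. Ramírez, B. Schlein, H.-T. Yau, *Bulk universality for Wigner matrices*, Comm. Pure Appl. Math. 63 (2010).
11. A. Figalli, A. Guionnet, *Universality in several-matrix models via approximate transport maps*, Acta Math. 217 (2016).
12. J. Fronk, T. Krüger, Y. Nemish, *Norm convergence rate for multivariate quadratic polynomials of Wigner matrices*, J. Funct. Anal. 287 (2024).
13. A. Guionnet, J. Huang, X. Wang, *Bulk universality for polynomials of Wigner matrices*, arXiv:2612.10014.
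14. U. Haagerup, H. Schultz, S. Thorbjørnsen, *A random matrix approach to the lack of projections in the reduced C\*-algebra of $\mathbb F_2$*, Adv. Math. 204 (2006).
15. M. B. Hastings, *Random unitaries give quantum expanders*, Phys. Rev. A 76 (2007).
16. K. Johansson, *Universality of the local spacing distribution in certain ensembles of Hermitian Wigner matrices*, Comm. Math. Phys. 215 (2001).
17. A. Lytova, L. Pastur, *Central limit theorem for linear eigenvalue statistics of random matrices with independent entries*, Ann. Probab. 37 (2009).
18. D. Shlyakhtenko, P. Skoufranis, *Freely independent random variables with non-atomic distributions*, Trans. Amer. Math. Soc. 367 (2015).
19. D. Voiculescu, *The analogues of entropy and of Fisher's information measure in free probability theory V*, Invent. Math. 132 (1998).
20. J. Volčič, *Free Bertini's theorem and applications*, Proc. Amer. Math. Soc. 148 (2020).
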